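\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Ch}{{\mathcal C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Resolution of $C^\infty$ functions and the region of meromorphy]
{Resolution of singularities for $C^{\infty}$ functions in all dimensions
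and the region of meromorphy of local zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-flat $C^\infty$ function of any number of variables
admits, after the addition of a flat function, a resolution of singularities
by finitely many blowings up with smooth centers. More generally, given a
closed set, this holds near every point of a dense open subset of it, with a
correction that is flat on the set.
We then determine the shape of the region of meromorphy of the local zeta
functions of each $C^\infty$ function $f$, with no correction and no hypothesis
on $f$. This region is always a half-plane or the whole plane. The poles in it
are negative rational numbers of order at most the dimension, and they govern
an asymptotic expansion of Laplace integrals. Its boundary line is a natural
boundary for all test functions outside a meagre set.
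\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a real-valued $C^\infty$ function of $n$ variables and let $\varphi$
be a test function. Their \emph{local zeta function} is the integral
\begin{equation}\label{eq:zeta}
Z(f,\varphi)(s)=\int_{\R^n}|f(x)|^s\varphi(x)\,dx ,
\end{equation}
which is holomorphic for $\re s>0$. We ask how far it extends, and to what
extent the singularities of $f$ can be resolved.

For real analytic $f$ both questions have classical answers. Hironaka's theorem
\cite{Hir64} turns $f$ into a monomial. From this, Bernstein and Gel'fand
\cite{BeG69} and Atiyah \cite{Ati70} deduced that \eqref{eq:zeta} is meromorphic
on $\C$, with negative rational poles of order at most $n$. Resolutions also
exist in quasianalytic classes \cite{BiM04} and for certain nondegenerate
$C^\infty$ functions \cite{KaN16}. In general, flat terms are an obstruction.
Kamimoto and Nose \cite{KaN19} showed that for
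\begin{equation}\label{eq:example}
f(x,y)=y^2+e^{-1/x^2}
\end{equation}
and related functions, \eqref{eq:zeta} has a singularity that is not a pole;
see also \cite{Gre06}, \cite{KaN20}, \cite{Nos22}.

Kamimoto \cite{Kam22} treated all non-flat functions of two variables. Using
Rychkov's factorization \cite{Ryc01}, he constructed blowings up that bring $f$
into the \emph{almost normal crossings} form
\begin{equation}\label{eq:almost2}
u(x,y)\,x^a\bigl(y^m+\varepsilon_1(x)y^{m-1}+\cdots+\varepsilon_m(x)\bigr),
\end{equation}
with $u(0,0)\ne0$ and flat $\varepsilon_j$, and he obtained an explicit
half-plane of meromorphy. His paper raises two further issues. The first is to
find such a desingularization in every dimension \cite[Section 1]{Kam22}. The
second is the true shape of the region of meromorphy: only half-planes are
considered there, and it is left open whether a non-polar singularity is
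isolated or lies on a natural boundary \cite[Sections 2 and 14.2]{Kam22}.
We deal with both issues for all $n$.

The geometric result, Theorem~\ref{thm:res}, gives more than an almost normal
crossings form. The flat errors on all charts come from a single flat function
on the base, and once it is subtracted, the conclusion of Hironaka's theorem
holds exactly. Moreover, the base point can be replaced by an arbitrary closed
set $K$. The proof has two steps. First, at a Baire generic point of $K$, the
Taylor series of the given functions along $K$ lie in an excellent ring.
Second, a resolution over this ring descends, by Popescu's theorem \cite{Pop86},
to an algebraic model of higher dimension, and we pull the model back by a
transversal $C^\infty$ map. Our ring is modelled on the Weierstrass systems of
Denef and Lipshitz \cite{DeL80}. The lifting of formal solutions to $C^\infty$
solutions goes back to Tougeron \cite{Tou76}, and approximation theorems were
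used to build equisingular algebraic families by Bilski, Parusi\'nski and Rond
\cite{BPR17}, following Mostowski.

The analytic result, Theorem~\ref{thm:half}, concerns each individual
$C^\infty$ function, flat or not. Its core is a rigidity phenomenon: if the
distribution $|f|^s$ can be continued along some path to a single point $s_0$,
then it is meromorphic on the whole half-plane $\re s>\re s_0$. On small balls
$f$ is close to a polynomial of bounded degree, a device familiar from the work
of Yomdin \cite{Yom87}. The volumes of the sublevel sets of such polynomials are
close to sums of powers and logarithms, except near a bounded number of scales.
Hence the localized zeta functions behave like lacunary series, and an argument
in the spirit of the gap theorems of Fabry, Ostrowski and P\'olya (see
\cite{Lev40}) applies. The resolution theorem, applied to the support of a
Laurent coefficient, then identifies the poles and bounds their order.

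Section~2 states the results. The geometric part occupies Sections~3--5: we
construct the excellent ring, then the algebraic model, and then the
resolution. The analytic part occupies Sections~6--9. Section~6 contains lemmas
on Laplace transforms, Section~7 treats polynomials, Section~8 proves the
rigidity phenomenon, and Section~9 completes the proofs. Section~10 gives
examples and open problems.

\medskip
{\it Notation and symbols.}
\begin{itemize}
\item Functions on $\R^n$ are real-valued. A function is \emph{flat on} a set if
all its derivatives, including the one of order zero, vanish there.
\item $\|\cdot\|_k$ is the $C^k$ norm, and $1_I$ is the indicator function of $I$.
\item For a function $w$ on $[0,\infty)$, we write
$\widehat w(s)=\int_0^\infty e^{-s\lambda}w(\lambda)\,d\lambda$.
\item ``Subanalytic'' means globally subanalytic.
\end{itemize}

\section{Description of the problems and the main results}

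\subsection{Resolution problem}

Let $C$ be a closed $C^\infty$ submanifold of a manifold $Y$, given locally by
functions $c_1,\dots,c_l$ with independent differentials. The blowing up of $Y$
along $C$ is given locally by
\begin{equation}\label{eq:blowup}
\{(x,\xi)\in Y\times{\mathbb P}^{l-1}:\ c_\mu(x)\xi_\nu=c_\nu(x)\xi_\mu
\ \text{ for all }\mu,\nu\}.
\end{equation}

\begin{definition}
A \emph{resolution of singularities} of $g_1,\dots,g_p\in C^\infty(U)$ is a
composition $\pi:Y_r\to\cdots\to Y_0=U$ of blowings up along closed $C^\infty$
submanifolds lying over $\{g_1\cdots g_p=0\}$, with the following property. Near
each point of $Y_r$ there are coordinates in which every $g_j\circ\pi$, and the
Jacobian $J_\pi$, is a monomial times a nowhere vanishing $C^\infty$ function.
\end{definition}

\begin{theorem}\label{thm:res}
Let $\Omega\subset\R^n$ be open and let $K$ be closed in $\Omega$. Let
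$f_1,\dots,f_p\in C^\infty(\Omega)$, none of which is flat at any point of $K$.
Then every point of a dense open subset of $K$ has a neighborhood $U$ in $\R^n$
on which there are $g_1,\dots,g_p\in C^\infty(U)$ such that
\begin{enumerate}
\item each $f_j-g_j$ is flat on $K\cap U$;
\item $g_1,\dots,g_p$ admit a resolution of singularities.
\end{enumerate}
\end{theorem}

The case $K=\{0\}$ answers the first issue of the Introduction.

\begin{corollary}\label{cor:point}
Let $f$ be $C^\infty$ and non-flat at $0\in\R^n$, with $f(0)=0$. Near $0$ there
is a function $g$, with the same Taylor series as $f$, that admits a resolution
of singularities $\pi$. One can choose $\pi$ so that each point of $\pi^{-1}(0)$
has local coordinates $w$ in which $\pi^{-1}(0)=\{w_1\cdots w_l=0\}$ and
\begin{equation}\label{eq:almostn}
f\circ\pi=u(w)\,w_1^{a_1}\cdots w_l^{a_l}
\bigl(w_{l+1}^{a_{l+1}}\cdots w_n^{a_n}+\varepsilon(w)\bigr),
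\end{equation}
where $u$ does not vanish and $\varepsilon$ is flat on $\pi^{-1}(0)$.
\end{corollary}

For $n=2$, Malgrange's preparation theorem turns \eqref{eq:almostn} into
\eqref{eq:almost2}.

\subsection{Meromorphic extension problem}

Fix a bounded open set $U\subset\R^n$ and a $C^\infty$ function $f$ on a
neighborhood of $\overline U$. Let $\D$ be the Fr\'echet space of $C^\infty$
functions on $\R^n$ that vanish outside $U$, and let $\D_+$ be the closed cone
of its nonnegative elements. Following \cite{Kam22}, put
\begin{align*}
\m(f,\varphi)&=\sup\{\rho\ge0:\ Z(f,\varphi)\text{ extends meromorphically to }
\re s>-\rho\},\\
\m(f)&=\inf\{\m(f,\varphi):\varphi\in\D\}\in[0,\infty].
\end{align*}
The definition only looks at half-planes. The next theorem shows that nothing
is lost in this way.

\begin{theorem}\label{thm:half}
The following hold for every $C^\infty$ function $f$.
\begin{enumerate}
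\item There is a set ${\mathcal P}$ of negative rational numbers, with no
accumulation point in the half-plane $\re s>-\m(f)$, that contains all poles of
all $Z(f,\varphi)$, $\varphi\in\D$, in this half-plane. These poles have order at
most $n$.
\item Suppose $\m(f)<\infty$. For all $\varphi$ outside a meagre subset of $\D$,
the line $\re s=-\m(f)$ is a natural boundary of $Z(f,\varphi)$. The same holds
with $\D_+$ in place of $\D$.
\item Let $0<\rho<\m(f)$ and $\varphi\in\D$. As $\tau\to\infty$,
\begin{equation}\label{eq:laplace}
\int e^{-\tau|f(x)|}\varphi(x)\,dx
=\sum_{\alpha}\sum_{j=0}^{n-1}c_{\alpha j}\,\tau^{-\alpha}(\log\tau)^j
+O(\tau^{-\rho}),
\end{equation}
where $\alpha$ runs over finitely many nonnegative rational numbers. Conversely,
if such an expansion holds for some $\rho$ and all $\varphi\in\D$, then
$\rho\le\m(f)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The distribution $|f|^s$ therefore has no isolated essential singularities, no
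branch points and no non-real poles. Either it is meromorphic on $\C$, or it has
a vertical natural boundary. For \eqref{eq:example} and a small neighborhood $U$
of the origin, we have $\m(f)=1/2$ by \cite{KaN19}. So the line $\re s=-1/2$ is a
natural boundary for generic $\varphi\geq0$, a possibility raised in
\cite[Section 14.2]{Kam22}. The genericity of $\varphi$ cannot be dropped from
(ii); see Section~\ref{sec:test}.
\end{remark}

The last theorem joins the two parts of the paper.

\begin{theorem}\label{thm:poles}
\begin{enumerate}
\item Every nonzero formal power series in $n$ variables is the Taylor series of
a $C^\infty$ function $g$ with $\m(g)=\infty$, for $U$ a small neighborhood of
the origin.
\item Let $f$ be arbitrary, and let $s_0$ be a pole of order $l$ of some
$Z(f,\varphi)$, with $\re s_0>-\m(f)$. Then near some $a\in U$ there is a function
$g$ that has the same Taylor series at $a$ as $f$, admits a resolution of
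singularities, and has a local zeta function with a pole of order at least $l$
at $s_0$.
\end{enumerate}
\end{theorem}

\section{Quasianalytic points of a closed set}

The points of $K$ near which the conclusion of Theorem~\ref{thm:res} holds form
an open subset of $K$. Since $\Omega$ may be replaced by any smaller open set,
it suffices to find one such point when $K\neq\emptyset$.

\subsection{Taylor series along a closed set}

Let $e$ be the least dimension of a $C^\infty$ submanifold that contains a
nonempty open subset of $K$, and let $d=n-e$. After shrinking $\Omega$ and
changing coordinates, we may assume that $x=(t,z)\in\R^e\times\R^d$ and
$\emptyset\ne K\subset\{z=0\}$. We regard $K$ as a subset of $\R^e$.

\begin{lemma}\label{lem:minimal}
A $C^\infty$ function of $t$ that vanishes on an open subset $V$ of $K$ is flat
on $V$.
\end{lemma}

\begin{proof}
If its differential were nonzero at a point of $V$, a neighborhood of that point
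in $V$ would lie in a submanifold of dimension $e-1$. So the first derivatives
vanish on $V$, and we repeat the argument.
\end{proof}

For $V$ open in $K$, let $A(V)$ be the ring of functions on $V$ that are locally
restrictions of $C^\infty$ functions of $t$. If $h$ is $C^\infty$ near $V$ in
$\R^n$, put
\[
Th=\sum_\alpha \frac{\partial_z^\alpha h(t,0)|_V}{\alpha!}\,z^\alpha\in A(V)[[z]].
\]
The map $T$ is a ring homomorphism. By Lemma~\ref{lem:minimal}, $Th=0$ if and
only if $h$ is flat on $V$. By a partition of unity, all elements of $A(V)$
extend to one fixed open subset of $\R^e$ that meets $K$ in $V$. Hence $T$ is
onto, by Borel's theorem with parameters. For $H\in A(V)[[z]]$ and $b\in V$, let
$H_b\in\R[[z]]$ be the series obtained by evaluating the coefficients at $b$.

\subsection{An excellent ring at a generic point}

\begin{proposition}\label{prop:W}
There are a point $a\in K$ and a subring $W$ of
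$\varinjlim_{V\ni a}A(V)[[z]]$, containing $\Q[z]$ and all $Tf_j$, with the
following properties.
\begin{enumerate}
\item The map $H\mapsto H_a$ is injective on $W$. We use it to regard $W$ as a
subring of $\R[[z]]$.
\item $\kk=W\cap\R$ is a field, and $W$ is an excellent regular local ring with
maximal ideal $(z)$ and completion $\kk[[z]]$.
\item $W$ is a filtered direct limit of smooth $\Q[z]$-algebras.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a countable base of $K$. For $V$ in this base, let $\Sigma(V)$ be the
smallest subrings of $A(V)[[z]]$ that contain $\Q[z]$ and the $Tf_j$, are
compatible with restriction, and are closed under the following operations:
\begin{enumerate}
\item[(a)] applying $\partial/\partial z_i$, setting $z_i=0$, and making an
invertible rational linear change of $z$;
\item[(b)] inverting an element whose constant term vanishes nowhere on $V$;
\item[(c)] for $1\le m\le d$, taking the quotient and the remainder in the formal
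Weierstrass division, with respect to $z_m$, of two series in $z_1,\dots,z_m$,
when the divisor is regular in $z_m$ of the same order at all points of $V$.
\end{enumerate}
Each operation is single-valued, so these rings are countable. For
$H\in\Sigma(V)$ the set $\{b\in V:H_b=0\}$ is closed in $V$, so its boundary in
$V$ is nowhere dense. By Baire's theorem there is a point $a\in K$ on none of
these boundaries. Then
\begin{equation}\label{eq:qa}
H\in\Sigma(V),\quad a\in V,\quad H_a=0\quad\Longrightarrow\quad H=0\text{ near }a .
\end{equation}
So $W=\varinjlim_{V\ni a}\Sigma(V)$ satisfies (i).

Put $W_m=W\cap\R[[z_1,\dots,z_m]]$. By (a) and (b), $\kk=W_0$ is a field,
$\kk[z]\subset W\subset\kk[[z]]$, and each $W_m$ is local. Suppose that
$H_a\in W_m$ is regular in $z_m$ of order $\mu$. The coefficients of
$1,z_m,\dots,z_m^{\mu-1}$ in $H$ belong to $\Sigma(V)$ and vanish at $a$. By
\eqref{eq:qa} they vanish near $a$, while the coefficient of $z_m^\mu$ has no zero
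near $a$. Thus (c) applies, and Weierstrass division holds in $W_m$.

Every nonzero $H\in W_m$ becomes regular in $z_m$ after a rational linear change,
and then $W_m/(H)$ is a finite $W_{m-1}$-module. By induction, $W$ is Noetherian.
Successive division by $z_d,\dots,z_1$ shows that its maximal ideal is $(z)$.
Its completion is therefore $\kk[[z]]$, and $W$ is regular of dimension $d$.
Finally, a $d$-dimensional regular local ring with a coefficient field $\kk$ of
characteristic zero is excellent if it has $\kk$-derivations $D_1,\dots,D_d$ and
elements $z_j$ with $D_iz_j=\delta_{ij}$ \cite[Theorem 102]{Mat80}. By (a), this
proves (ii).

The homomorphism $\Q[z]\to\kk[[z]]$ is regular and $W\to\kk[[z]]$ is faithfully
flat. Hence $\Q[z]\to W$ is regular \cite[Theorem 32.1]{Mat86}. Popescu's theorem
\cite{Pop86} says that a regular homomorphism of Noetherian rings is a filtered
direct limit of smooth ones, which gives (iii).
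\end{proof}

\section{Construction of an algebraic model}

\subsection{Resolution over $W$}

Put $\phi_j=Tf_j\in W$ and $\phi=\phi_1\cdots\phi_p$. Since no $f_j$ is flat on
$K$ near $a$, we have $\phi\ne0$. We use Hironaka's theorem in the form proved by
Temkin for regular excellent schemes of characteristic zero
\cite[Theorem 1.1.11]{Tem18}. It gives blowings up
\[
X_r\to\cdots\to X_0=\Spec W,
\]
with regular centers $C_i\subset X_i$ lying over $\{\phi=0\}$, such that the zero
set of $\phi$ on $X_r$ is a simple normal crossings divisor. We record this in
finite terms.

\begin{enumerate}
\item[(L1)] For $i<r$, the scheme $X_i$ is covered by finitely many affine open
sets, on each of which the ideal of $C_i$ has generators $c_1,\dots,c_l$, this
ideal contains a power of $\phi$, and $X_{i+1}$ is given by the equations
\eqref{eq:blowup}.
\item[(L2)] $X_r$ is covered by finitely many affine open sets, on each of which
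there are functions $w_1,w_2,\dots$ such that every $\phi_j$ is a unit times a
monomial in $w$, and the pull-back of the ideal of every $C_i$ is generated by a
monomial in $w$.
\item[(L3)] At each point of $C_i$, the functions $c_\mu$ are part of a regular
system of parameters. At each point of $X_r$, the same is true of those $w_\mu$
that vanish there.
\end{enumerate}

\subsection{Descent}

The schemes, covers, functions and identities in (L1) and (L2) are of finite
presentation over $W$. By Proposition~\ref{prop:W} (iii) and \cite[\S8]{EGA},
they are defined over a smooth $\Q[z]$-algebra $B$ with a homomorphism
$\theta:B\to W$. Thus there are $B$-schemes $X_i^B$ with $X_0^B=\Spec B$, closed
subschemes $C^B_i$, and elements $F_j\in B$, which satisfy (L1) and (L2) and give
back $X_i$, $C_i$, $\phi_j$ after base change. We do not try to descend (L3).

The constant term of $\theta$ defines a real point $o$ of $\Spec B$. After
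inverting an element that does not vanish at $o$, we may assume that
\[
B=\Q[z,u_1,\dots,u_N,v_1,\dots,v_c]/(P_1,\dots,P_c),
\]
with $\det(\partial P/\partial v)$ invertible in $B$. Let $\M_i=X_i^B(\R)$.
Near $o$, the set $\M_0$ is an analytic graph $v=\Psi(z,u)$. Subtracting from $u$
a real affine function of $z$, we get analytic coordinates $(z,y)$ on $\M_0$,
centered at $o$, with
\begin{equation}\label{eq:y}
\theta(y_\nu)\in(z)^2\subset\R[[z]]\qquad(1\le\nu\le N).
\end{equation}
The maps $\M_i\to\M_0$ are proper by (L1). Let $E_i$ be the fiber over $o$.

\subsection{Transversality}

\begin{lemma}\label{lem:trans}
Let $P\in E_i$.
\begin{enumerate}
\item $X_i^B\otimes\R$ is smooth of dimension $d+N$ at $P$.
\item The differentials $dy_1,\dots,dy_N$ are linearly independent at $P$. They
remain so together with all $dc_\mu$ if $P\in C_i^B$, and together with the
$dw_\mu$ such that $w_\mu(P)=0$ if $i=r$.
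\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) holds for $i=0$. By (L1), assertions (i) and (ii) at level $i$ imply
(i) at level $i+1$. It remains to deduce (ii) from (i). Consider
\[
\widehat X=X_i\times_W\Spec\R[[z]]=X_i^B\times_B\Spec\R[[z]],
\]
and regard $P$ as a point of $\widehat X$. By \eqref{eq:y}, the map
$B\otimes\R\to\R[[z]]/(z)^2$ is onto, and its kernel is generated by $y$ and the
square of the maximal ideal of $o$. Hence the cotangent space of $\widehat X$ at
$P$ is
\begin{equation}\label{eq:cot}
T_P^*\M_i\big/\langle dy_1,\dots,dy_N\rangle .
\end{equation}

Let $Q\in X_i$ be the image of $P$. Since $W\to\kk[[z]]\to\R[[z]]$ is flat, so is
${\mathcal O}_{X_i,Q}\to{\mathcal O}_{\widehat X,P}$. Its closed fiber is a
localization of $\kappa(Q)\otimes_\kk\R$, which is regular because the
characteristic is zero. Therefore ${\mathcal O}_{\widehat X,P}$ is regular, and a
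regular system of parameters at $Q$ extends to one at $P$
\cite[Theorem 23.7]{Mat86}. Moreover $\dim\widehat X\le d$, because $\widehat X$
is obtained from $\Spec\R[[z]]$ by blowings up. So \eqref{eq:cot} has dimension at
most $d$, and (i) shows that the $dy_\nu$ are independent. By (L3), the $dc_\mu$,
or the relevant $dw_\mu$, are independent in \eqref{eq:cot}.
\end{proof}

\section{Proof of Theorem~\ref{thm:res}}

Choose $C^\infty$ germs $\tilde u,\tilde v$ at $a$ with $T\tilde u=\theta(u)$ and
$T\tilde v=\theta(v)$ in $W$. Then $P(z,\tilde u,\tilde v)$ is flat on $K$ near
$a$. Near $o$, the vector $P(z,u,v)$ equals an invertible analytic matrix times
$v-\Psi(z,u)$. Hence $\tilde v-\Psi(z,\tilde u)$ is flat on $K$ near $a$. On a small
neighborhood $U$ of $a$, define
\[
\sigma=(z,\tilde u,\Psi(z,\tilde u)):U\to\M_0,\qquad g_j=F_j\circ\sigma .
\]
Then $Tg_j=\theta(F_j)=Tf_j$, so $f_j-g_j$ is flat on $K\cap U$. In the coordinates
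$(z,y)$ we have $\sigma(t,z)=(z,\gamma(t,z))$, and \eqref{eq:y} gives
$\gamma(a)=0$ and $\partial_z\gamma(a)=0$.

Let $Y_i=U\times_{\M_0}\M_i$. This space is proper over $U$. It is defined in an
open subset of $\R^e\times\M_i$ by the $N$ equations $y=\gamma(t,z)$. At a point
over $a$, these equations have differentials $dy-\partial_t\gamma(a)\,dt$. By
Lemma~\ref{lem:trans}, near that point $Y_i$ is a $C^\infty$ manifold of dimension
$e+d=n$. The same lemma shows that the $c_\mu$ have independent differentials on
$Y_i$ if the point lies on the center, and that the vanishing $w_\mu$ are part of a
coordinate system if $i=r$. These conditions are open. By properness they hold at
all points of $Y_i$ after $U$ is shrunk.

Now (L1) says that $Y_{i+1}\to Y_i$ is the blowing up along the submanifold
$\{c=0\}$, and that this submanifold lies over $\{g_1\cdots g_p=0\}$. By (L2), each
$g_j\circ\pi$ is a unit times a monomial in $w$. The Jacobian of
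\eqref{eq:blowup} is a unit times the $(l-1)$-th power of a generator of the
pulled-back ideal of the center. By (L2) and the chain rule, $J_\pi$ is also a unit
times a monomial in $w$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:point}]
Apply the theorem to $K=\{0\}$, $f_1=f$ and $f_2=|x|^2$, and put $g=g_1$. On a small
$U$ the function $g_2$ vanishes only at $0$. So $\pi^{-1}(0)=\{g_2\circ\pi=0\}$ is
locally of the form $\{w_1\cdots w_l=0\}$. The function $(f-g)\circ\pi$ is flat on
this set. It therefore remains smooth and flat after division by any monomial in
$w_1,\dots,w_l$, which gives \eqref{eq:almostn}.
\end{proof}

\section{Auxiliary lemmas}

\subsection{Continuation along a chain}

A \emph{chain} is a finite sequence $\Ch=(G_0,\dots,G_l)$ of open discs in $\C$
with $G_0\subset\{\re s>1\}$ and $G_i\cap G_{i+1}\neq\emptyset$. A function $F$ on
$G_0$ \emph{continues along $\Ch$ with bound $A$} if there are holomorphic
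functions $F_i$ on $G_i$ such that $F_0=F$, $F_i=F_{i+1}$ on $G_i\cap G_{i+1}$, and
$|F_i|\le A$. The two-constants theorem, applied to each disc in turn, gives the
following.

\begin{lemma}\label{lem:two}
For every compact set $L\subset G_l$ there is $\omega\in(0,1]$ with the following
property. If $F$ continues along $\Ch$ with bound $A$, and
$|F|\le\varepsilon\le A$ on $G_0$, then $|F_l|\le A^{1-\omega}\varepsilon^\omega$
on $L$.
\end{lemma}

\subsection{A Fabry-type lemma}

In the next lemma it is essential that $M$ does not depend on $m$.

\begin{lemma}\label{lem:gap}
Let $s_0$ be a point of the last disc of a chain $\Ch$, and let $L$ be a compact
subset of $\{\re s>\re s_0\}$. There is $M\ge|s_0|+2$ such that, for every
$\epsilon\in(0,1)$ and $m\in\N$, some $\eta>0$ has the following property. Let
$\Lambda\ge1/\eta$, and let $w$ be a measurable function on $[0,\infty)$ such that
\begin{enumerate}
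\item[(a)] $|w|\le e^{\eta\Lambda}$;
\item[(b)] the integral of $|w|$ over the complement in $[0,M\Lambda]$ of some $m$
intervals of length at most $\eta\Lambda$ is at most $e^{-M\Lambda}$;
\item[(c)] $\widehat w$ continues along $\Ch$ with bound $e^{\epsilon\Lambda}$.
\end{enumerate}
Then there is a measurable set $I\subset[0,2\Lambda]$ such that
\[
|\widehat{w1_I}|\le e^{2\epsilon\Lambda}\ \text{ on }L,\qquad
|\widehat w-\widehat{w1_I}|\le e^{-\Lambda/2}\ \text{ on }\{\re s\ge1\}.
\]
\end{lemma}

\begin{proof}
Shrink the discs slightly to obtain a chain $\Ch'$ whose last disc still contains
$s_0$. Put $\sigma_0=\min_L\re s$. In the last disc of $\Ch'$, choose a closed disc
$G^*$ centered at $s_0$ on which $\re s\le\sigma_0$. Let $\omega$ be given by
Lemma~\ref{lem:two} for $\Ch'$ and $G^*$. Let $R>1$ bound $|s|$ on $\Ch$, and put
$M=(R+2)/\omega$.

If the assertion fails for some $\epsilon$ and $m$, there is a sequence of
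counterexamples with $\eta\to0$, and hence $\Lambda\to\infty$. All limits below refer
to this sequence. Passing to a subsequence, we may assume that the $m$ intervals,
rescaled by $1/\Lambda$, converge to points of $[0,M]$. Let $\mu_1,\mu_2,\dots$ be the
distinct limits. For some positive $\eta'\to0$, the intervals then lie in the
disjoint sets
\[
I_j=\{\lambda\in[0,M\Lambda]:|\lambda/\Lambda-\mu_j|\le\eta'\}.
\]
Put $w_j=w1_{I_j}$ and $I=\bigcup_{\mu_j\le1}I_j$. For $\re s\ge1$, conditions (a)
and (b) eventually give
$|\widehat w-\widehat{w1_I}|\le e^{-M\Lambda}+e^{(\eta-1)\Lambda}\le e^{-\Lambda/2}$.
To reach a contradiction, it suffices to show for each $j$ with $\mu_j\le1$ that
\begin{equation}\label{eq:cluster}
|\widehat w_j|\le e^{(\epsilon+o(1))\Lambda}\quad\text{on }L.
\end{equation}

\emph{Step 1: a polynomial that isolates $w_j$.}
Fix a real polynomial $\ell$ with $\ell(\mu_i)=\delta_{ij}$. Put
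$p=\lceil\Lambda/\sqrt{\log(1/\eta')}\,\rceil$ and
\[
H(y)=\sum_{i=p}^{2p}\binom{2p}{i}y^i(1-y)^{2p-i},\qquad Q=H\circ\ell .
\]
We have $|H(y)|\le(8|y|)^p$ for $|y|\le1$, and $|1-H(y)|\le(8|1-y|)^p$ for
$|1-y|\le1$. Since $(p/\Lambda)\log(1/\eta')\to\infty$, eventually
\[
|Q(\lambda/\Lambda)-\delta_{ij}|\le(C\eta')^p\le e^{-2M\Lambda}\quad\text{on }I_i .
\]
The degree of $Q$ is $O(p)=o(\Lambda)$, and the sum of the absolute values of its
coefficients is $e^{O(p)}=e^{o(\Lambda)}$. In particular,
$|Q(\lambda/\Lambda)|\le e^{o(1)(\Lambda+\lambda)}$ for all $\lambda\geq0$. The Laplace
transform of $Q(\lambda/\Lambda)w-w_j$ is
\[
F=Q(-\Lambda^{-1}\partial_s)\widehat w-\widehat w_j .
\]
By these estimates, (a) and (b), we have $|F|\le e^{(-M+o(1))\Lambda}$ for
$\re s\ge1$.

\emph{Step 2: an estimate near $s_0$.}
By (c) and Cauchy's inequalities, $\Lambda^{-i}\partial_s^i\widehat w$ is bounded along
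$\Ch'$ by $(Ci/\Lambda)^ie^{\epsilon\Lambda}$. This is at most $e^{\epsilon\Lambda}$
for $i\le\deg Q$. So $Q(-\Lambda^{-1}\partial_s)\widehat w$ continues along $\Ch'$ with
bound $e^{(\epsilon+o(1))\Lambda}$. Since $\mu_j\le1$, the entire function
$\widehat w_j$ is bounded there by $e^{(R+o(1))\Lambda}$. Hence $F$ continues along
$\Ch'$ with bound $e^{(R+1)\Lambda}$. Lemma~\ref{lem:two} and the choice of $M$ give
$|F|\le1$ on $G^*$. Therefore $|\widehat w_j|\le e^{(\epsilon+o(1))\Lambda}$ on $G^*$.

\emph{Step 3: from $s_0$ to $L$.}
The entire function $\Phi(s)=e^{\mu_j\Lambda s}\widehat w_j(s)$ is bounded by
$e^{o(\Lambda)}$ on every fixed disc, because $\eta,\eta'\to0$. On $G^*$ it is bounded
by $e^{(\epsilon+\mu_j\sigma_0+o(1))\Lambda}$. Apply Hadamard's three circles theorem
to $\partial G^*$, a fixed circle around $L$, and an outer circle of radius $R'$. The
weight of the inner circle tends to $1$ as $R'\to\infty$. Hence
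$|\Phi|\le e^{(\epsilon+\mu_j\sigma_0+o(1))\Lambda}$ on $L$. Since
$\re s\ge\sigma_0$ on $L$, this proves \eqref{eq:cluster}.
\end{proof}

\subsection{Functions with few changes of sign}

We say that a real function $u$ on an interval \emph{changes sign at most $m'$
times} if there are $\nu\le m'$ points $\lambda_i$ in it such that
$u(\lambda)\prod_i(\lambda-\lambda_i)$ is either nonnegative almost everywhere or
nonpositive almost everywhere.

\begin{lemma}\label{lem:sign}
Let $\Lambda\ge1$. Suppose that $u\in L^1[0,2\Lambda]$ changes sign at most $m'$
times. For $\re s\ge-\rho$ we have
\[
|\widehat u(s)|\le C(m',\rho)\,\Lambda^{m'}(1+|s|)^{m'}
\max_{i\le m'}|\widehat u^{(i)}(-\rho)| .
\]
\end{lemma}

\begin{proof}
Put $\psi(\lambda)=e^{-(s+\rho)\lambda}$ and
$\Pi_i(\lambda)=\prod_{l\le i}(\lambda-\lambda_l)$. Newton's interpolation formula gives
\[
\psi=\sum_{i<\nu}d_i\Pi_i+d_\nu(\lambda)\Pi_\nu .
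\]
The divided differences satisfy
$|d_i|\le\sup_{\lambda\geq0}|\psi^{(i)}|\le|s+\rho|^i$. Multiply by $e^{\rho\lambda}u$
and integrate. Since $u\Pi_\nu$ has constant sign,
\[
|\widehat u(s)|\le\sum_{i\le\nu}|s+\rho|^i
\Bigl|\int e^{\rho\lambda}u\,\Pi_i\,d\lambda\Bigr| .
\]
Each integral is a combination of derivatives of $\widehat u$ at $-\rho$, with
coefficients $O(\Lambda^{m'})$.
\end{proof}

\section{Sublevel sets of polynomials}

For $h>0$ put $(\tau_hv)(\lambda)=v(\lambda-h)$. By a \emph{difference operator of step
$h$} we mean a product
\begin{equation}\label{eq:Delta}
\Delta=\prod_\alpha(1-e^{-h\alpha}\tau_h)
\end{equation}
over a finite list of rational numbers $\alpha$, with repetitions allowed, that
contains $0$. If $\alpha$ occurs more than $j$ times in the list, then $\Delta$
annihilates $\lambda^je^{-\alpha\lambda}$.

Fix $D\in\N$ and a bounded semialgebraic function $\beta$ supported in the unit ball
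of $\R^n$. Give the space of polynomials of degree less than $D$ the supremum norm on
the unit ball, and fix a closed ball ${\mathcal K}$ in this space. For such a
polynomial $P$, put
\[
v_P(\lambda)=\int_{\{|P(\xi)|>e^{-\lambda}\}}\beta(\xi)\,d\xi .
\]

\begin{proposition}\label{prop:poly}
There is $m\in\N$ with the following property. For all $M,\eta,h>0$ there are a
difference operator $\Delta$ of step $h$ and numbers $m',\Lambda_0$ such that, for
every $\Lambda\ge\Lambda_0$ and $P\in{\mathcal K}$, some polynomial $P'$ of degree less
than $D$ satisfies:
\begin{enumerate}
\item $\|P-P'\|\le e^{-3M\Lambda}$;
\item $|\Delta v_{P'}|\le e^{-3M\Lambda}$ on $[0,M\Lambda]$ outside $m$ intervals of
length $\eta\Lambda$;
\item $\Delta v_{P'}$ changes sign at most $m'$ times.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $t=e^{-\lambda}$. By \cite{CLR00} and \cite[Theorem 1.3]{ClM11}, the function
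$v_P(\lambda)$ is a finite sum of products $g\log h_1\cdots\log h_l$, where $g$ and the
$h_i>0$ are subanalytic functions of $(P,t)$. So $\Delta v_P(\lambda)$ is definable in
the o-minimal structure $\R_{\rm an,exp}$ \cite{DrM94}. This gives (iii) for every
$\Delta$, uniformly in the polynomial.

We apply the subanalytic preparation theorem (\cite{Par94}, \cite{LiR97}; see
\cite{ClM11} for several functions at once) to all $g$ and $h_i$. It partitions the
$(P,t)$-space into finitely many subanalytic cells, whose fibers over $P$ are points
or intervals. On each cell with interval fibers there is a subanalytic function
$\vartheta(P)\neq t$ such that each of our functions has the form
\begin{equation}\label{eq:prep}
A(P)\,|t-\vartheta|^{\alpha}\;
{\mathcal U}\bigl(a_1(P)|t-\vartheta|^{\gamma_1},a_2(P)|t-\vartheta|^{\gamma_2},\dots\bigr).
\end{equation}
Here $A$ and the $a_i$ are subanalytic, the exponents are rational, the finitely many
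arguments of ${\mathcal U}$ are bounded on the cell, and ${\mathcal U}$ is analytic and
nonzero near the closure of their range.

Cut each cell at $t=|\vartheta|/2$ and $t=2|\vartheta|$. On the middle piece, $\lambda$
ranges over an interval of length at most $\log4$. On the other two pieces,
$|t-\vartheta|$ equals $|\vartheta|(1-t/\vartheta)$ or $t(1-\vartheta/t)$. Adding the
ratio $t/\vartheta$ or $\vartheta/t$ to the arguments, we obtain \eqref{eq:prep} with
$\vartheta=0$.

Thus there is $m$ such that, for each $P$, at most $m$ points divide the $\lambda$-axis
into intervals $J$ of the following kind. Either $J$ has length at most $\log4$, or on
$J$ the function $v_P$ is a sum of boundedly many terms
\begin{equation}\label{eq:terms}
\tilde A(P)\,\lambda^je^{-\alpha\lambda}\,
\Phi\bigl(a_1(P)e^{-\gamma_1\lambda},a_2(P)e^{-\gamma_2\lambda},\dots\bigr).
\end{equation}
The exponents and the functions $\Phi$ come from finite lists, and we may extend each
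$\Phi$ to a compactly supported $C^\infty$ function. The coefficient $\tilde A$ is a
constant times one of the functions $A$, times logarithms of some functions $|A|$. If
$\gamma_i\ne0$, the boundedness of the $i$-th argument on $J$ implies that
\begin{equation}\label{eq:decay}
|a_i(P)e^{-\gamma_i\lambda}|\le Ce^{-|\gamma_i|\operatorname{dist}(\lambda,\R\setminus J)}
\qquad(\lambda\in J).
\end{equation}

We next choose $P'$ so as to control $\tilde A$. Let $G(P)\geq1$ be a subanalytic
function that dominates all $|A(P)|$, and also $1/|A(P)|$ for those $A$ that occur
under a logarithm. The function
\[
\varepsilon\longmapsto\sup_{P\in{\mathcal K}}\ \inf_{\|P'-P\|<\varepsilon}G(P')
\]
is subanalytic. It is finite because ${\mathcal K}$ has a finite $\varepsilon$-net, so it
grows at most like a power of $1/\varepsilon$. Hence we can choose $P'$ satisfying (i)
and $G(P')\le e^{C_1\Lambda}$. The factor in front of $\Phi$ in \eqref{eq:terms} is then
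at most $e^{C_2\Lambda}$ for $|\lambda|\le M\Lambda$ and large $\Lambda$.

Expand each $\Phi$ at $0$ to order $N$ in the arguments with $\gamma_i\ne0$. On $J$,
this writes $v_{P'}$ as a linear combination of functions $\lambda^je^{-\alpha\lambda}$,
taken from a finite list that depends only on $N$, plus a remainder. Suppose that
$|\lambda|\le M\Lambda$ and that $\lambda$ is at distance at least $\eta\Lambda/4$ from
the division points. By \eqref{eq:decay}, the remainder is then at most
$C_Ne^{(C_2-cN\eta)\Lambda}$, where $c>0$ and $C_2$ do not depend on $N$. Choose $N$ with
$cN\eta>C_2+3M+1$, and choose $\Delta$ annihilating the finite list. The value
$\Delta v_{P'}(\lambda)$ involves only points at bounded distance to the left of
$\lambda$. So for large $\Lambda$, (ii) holds at distance at least $\eta\Lambda/2$ from
the division points.
\end{proof}

\section{From one point to a half-plane}

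Multiplying $f$ by a constant $c>0$ multiplies $Z(f,\varphi)$ by $c^s$. We therefore
assume from now on that $|f|\le1$ on $U$.

\begin{proposition}\label{prop:rigid}
Let $s_0$ be a point of the last disc of a chain $\Ch$. Suppose that there are $A$ and
$k$ such that, for every $\psi\in\D_+$, the function $Z(f,\psi)$ continues along $\Ch$
with bound $A\|\psi\|_k$. Let $0<\rho_1<-\re s_0$. Then there are a nonzero polynomial
$b$ with rational roots and constants $C,D,N$ such that, for every $\varphi\in\D$, the
function $b\,Z(f,\varphi)$ extends holomorphically to $\re s>-\rho_1$ and satisfies there
\begin{equation}\label{eq:growth}
|b(s)Z(f,\varphi)(s)|\le C\|\varphi\|_D(1+|s|)^N .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of constants.}
Fix $h>0$ and $\rho_1<\rho_2<\rho<-\re s_0$. Let $L$ be a closed disc centered at
$-\rho$ and contained in $\{\re s>\re s_0\}$. Put
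\[
\kappa=\frac{\rho-\rho_2}{1+\rho},\qquad \epsilon=\frac{\kappa}{12},\qquad
\delta=\frac{\epsilon}{n+k+1}.
\]
Take $M$ from Lemma~\ref{lem:gap}, and an integer $D\ge3M/\delta$. Choose a polynomial
$p$ such that the $C^k$ function
\[
\beta(\xi)=p(\xi)\max(1-|\xi|^2,0)^{k+1}
\]
has integral $1$ and vanishing moments of orders $1,\dots,D-1$. This is possible
because the moment matrix of the weight is positive definite. Let ${\mathcal K}$ contain
the Taylor polynomials of degree less than $D$ of all functions $\xi\mapsto f(x_0+r\xi)$
with $x_0\in U$ and $r\le1$. Now take, in this order, $m$ from
Proposition~\ref{prop:poly}, $\eta$ from Lemma~\ref{lem:gap}, and $\Delta,m'$ from
Proposition~\ref{prop:poly}. With the notation of \eqref{eq:Delta}, define the entire
function
\[
q(s)=s^{-1}\prod_\alpha\bigl(1-e^{-h(s+\alpha)}\bigr).
\]
Let $\Lambda$ be a large integer and put $r=e^{-\delta\Lambda}$. The constants below do
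not depend on $\Lambda$, $x_0$ or $\varphi$.

\emph{Step 2: one small ball.}
Suppose that the closed ball of radius $r$ about $x_0$ lies in $U$. Put
\[
\beta_{x_0}(x)=r^{-n}\beta\Bigl(\frac{x-x_0}{r}\Bigr),\qquad
V(\lambda)=\int_{\{|f(x_0+r\xi)|>e^{-\lambda}\}}\beta(\xi)\,d\xi,\qquad w=\Delta V .
\]
The function $w$ is bounded and vanishes for $\lambda\le0$. By Fubini's theorem,
$\widehat w=q\,Z(f,\beta_{x_0})$.

The function $\beta$ is a difference of two nonnegative $C^k$ functions supported in the
unit ball. By mollification, the hypothesis shows that $Z(f,\beta_{x_0})$ continues along
$\Ch$ with bound $Cr^{-n-k}$. Hence $w$ satisfies conditions (a) and (c) of
Lemma~\ref{lem:gap} when $\Lambda$ is large.

Let $P\in{\mathcal K}$ be the Taylor polynomial of $f(x_0+r\xi)$, and take $P'$ from
Proposition~\ref{prop:poly}. On the unit ball,
$|f(x_0+r\xi)-P'(\xi)|\le Ce^{-3M\Lambda}$. For fixed $\xi$, the set of
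$\lambda\le M\Lambda$ for which $e^{-\lambda}$ lies between $|f(x_0+r\xi)|$ and
$|P'(\xi)|$ therefore has measure at most $Ce^{-2M\Lambda}$. It follows that
\begin{equation}\label{eq:L1}
\int_0^{M\Lambda}|w-\Delta v_{P'}|\,d\lambda\le Ce^{-2M\Lambda}.
\end{equation}
Together with Proposition~\ref{prop:poly} (ii), this gives condition (b). Let $I$ be the
set provided by Lemma~\ref{lem:gap}, and put $u=1_I\Delta v_{P'}$. By \eqref{eq:L1} and
$M\ge|s_0|+2$, we have $|\widehat u|\le2e^{2\epsilon\Lambda}$ on $L$, and
\begin{equation}\label{eq:local1}
|q\,Z(f,\beta_{x_0})-\widehat u|\le2e^{-\Lambda/2}\qquad(\re s\ge1).
\end{equation}
The function $u$ changes sign at most $m'$ times. Cauchy's inequalities on $L$ and
Lemma~\ref{lem:sign} give
\begin{equation}\label{eq:local2}
|\widehat u(s)|\le Ce^{3\epsilon\Lambda}(1+|s|)^{m'}\qquad(\re s\ge-\rho).
\end{equation}

\emph{Step 3: summation over the balls.}
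Let $\varphi\in\D$ with $\|\varphi\|_D=1$. The moment conditions give, uniformly,
\[
\varphi=\int\varphi(x_0)\beta_{x_0}\,dx_0+O(r^D).
\]
Within distance $r$ of the complement of $U$ we have $\varphi=O(r^D)$, so these centers
$x_0$ may be discarded. Approximating the remaining integral by a finite sum, we get
\[
\varphi=\sum_ic_i\beta_{x_i}+O(r^D),\qquad\sum_i|c_i|\le C,
\]
where each $x_i$ is as in Step~2. Let $u_i$ be the function found there for $x_i$, and put
$E_\Lambda=\sum_ic_i\widehat u_i$. This entire function satisfies the bound
\eqref{eq:local2}. By \eqref{eq:local1},
\[
|q\,Z(f,\varphi)-E_\Lambda|\le Ce^{-\Lambda/2}\qquad(\re s\ge1).
\]
Apply the three lines theorem to $(E_{\Lambda+1}-E_\Lambda)/(s+\rho+1)^{m'}$ on the strip
$-\rho\le\re s\le1$. For $\re s\ge-\rho_2$ we obtain
\[
|E_{\Lambda+1}-E_\Lambda|\le Ce^{(3\epsilon-\kappa/2)\Lambda}(1+|s|)^{m'}
=Ce^{-\kappa\Lambda/4}(1+|s|)^{m'} .
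\]
So $E_\Lambda$ converges as $\Lambda\to\infty$. Hence $q\,Z(f,\varphi)$ extends
holomorphically to $\re s>-\rho_2$, with the bound $C(1+|s|)^{m'}$.

\emph{Step 4: removal of $q$.}
The zeros of $q$ lie in the set of points $-\alpha+2\pi i\nu/h$ with $\nu\in\Z$. Apply
Steps~1--3 with $h=1$ and with $h=\sqrt2$. The two functions $q$ have no common non-real
zero, so all poles of $Z(f,\varphi)$ in $\re s>-\rho_2$ are real. Take $h=1$ and
$b(s)=\prod_\alpha(s+\alpha)$. Then $b\,Z(f,\varphi)$ is holomorphic for $\re s>-\rho_2$.
By periodicity, $|sq(s)|$ is bounded below on this half-plane outside discs of a small
fixed radius about its zeros. This gives \eqref{eq:growth} outside the discs, and the
maximum principle gives it inside them.
\end{proof}

\section{Proofs of Theorems~\ref{thm:half} and \ref{thm:poles}}

\subsection{The half-plane and its boundary}\label{sec:baire}

Consider the countably many chains $\Ch$ whose discs have rational centers and radii. For
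$A\in\N$, let $\D(\Ch,A)$ be the set of $\varphi\in\D$ such that $Z(f,\varphi)$ continues
along $\Ch$ with bound $A$. This set is closed, by Montel's theorem.

Suppose that it contains a neighborhood of some $\varphi_0$, in $\D$ or in $\D_+$. Then for
some $k$ it contains $\varphi_0+\psi$ for all $\psi\in\D_+$ with $\|\psi\|_k$ small. By
linearity, the hypothesis of Proposition~\ref{prop:rigid} holds for $\Ch$.

Let $0<\rho<\m(f)$. Every $\varphi\in\D$ belongs to some $\D(\Ch,A)$ such that the last disc
of $\Ch$ meets $\{\re s<-\rho\}$. By Baire's theorem one of these sets has an interior
point. So \eqref{eq:growth} holds on $\re s>-\rho$. There are no poles with $\re s\ge0$,
because $Z(f,\varphi)$ is bounded for $\re s>0$. This proves Theorem~\ref{thm:half} (i),
except for the bound on the order, which is proved in Section~\ref{sec:order}.

Now suppose that the last disc of $\Ch$ meets $\{\re s<-\m(f)\}$. Then $\D(\Ch,A)$ is nowhere
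dense in $\D$, and its intersection with $\D_+$ is nowhere dense in $\D_+$. Otherwise
Proposition~\ref{prop:rigid} would give a larger half-plane of meromorphy for all
$\varphi\in\D$. If $Z(f,\varphi)$ extends meromorphically across some point of the line
$\re s=-\m(f)$, then $\varphi$ lies in one of these countably many sets. This proves
Theorem~\ref{thm:half} (ii).

\subsection{The poles}\label{sec:order}

Suppose that $g$ admits a resolution of singularities. We recall the computation of
\cite{BeG69}, \cite{Ati70}, which uses only the smoothness of the units. By a partition of
unity on $Y_r$, the function $Z(g,\psi)$ is a finite sum of integrals
\[
\int_{[0,\infty)^n}\prod_{i=1}^n w_i^{a_is+\nu_i}\;|u(w)|^s\,\psi(\pi(w))\,\chi(w)\,dw ,
\]
with $u$ nowhere zero and $\chi$ compactly supported. Integration by parts shows that it is
meromorphic on $\C$, with poles of order at most $n$. On a compact set of $s$, after the
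poles are cleared, it is bounded by $C\|\psi\|_k$ for $\psi$ supported in a fixed compact
set. With Borel's theorem and Theorem~\ref{thm:res} for $K=\{0\}$, this proves
Theorem~\ref{thm:poles} (i).

Let $s_0$ and $l$ be as in Theorem~\ref{thm:poles} (ii). For any function $g$ under
consideration, let $S_g(\psi)$ be the coefficient of $(s-s_0)^{-l}$ in $Z(g,\psi)$. By
\eqref{eq:growth}, $S_f$ is continuous on $\D$. Since $C_0^\infty(U)$ is dense in $\D$, it is
a nonzero distribution on $U$. Let $K$ be its support.

If $f$ is flat on a nonempty open subset of $K$, choose $a$ in that subset and put $g=0$.
Otherwise apply Theorem~\ref{thm:res} near a point of $K$ at which $f$ is not flat. In both
cases we get $a\in K$, a neighborhood $U'\subset U$ of $a$, and a function $g$ such that $f-g$
is flat on $K\cap U'$. Moreover, $g$ is zero or admits a resolution. Choose
$\psi\in C_0^\infty(U')$ with $S_f(\psi)\ne0$.

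For small $r>0$, let $\chi_r$ be equal to $1$ near $K$, supported within distance $r$ of $K$,
and such that $\|\chi_r\|_k\le C_kr^{-k}$ for all $k$. Fix a chain that is relatively compact
in $\{\re s>-\m(f)\}$ and whose last disc contains $s_0$. For a suitable nonzero polynomial
$b$, the functions
\[
F_r=b\cdot\bigl(Z(f,\chi_r\psi)-Z(g,\chi_r\psi)\bigr)
\]
continue along this chain with bound $Cr^{-k}$, for a fixed $k$. On the first disc,
$F_r=O(r^N)$ for every $N$, because $f-g=O(r^N)$ on the support of $\chi_r\psi$. By
Lemma~\ref{lem:two}, $F_r\to0$ uniformly near $s_0$. Since $S_f$ is supported in $K$, we have
$S_f(\chi_r\psi)=S_f(\psi)$. Therefore
\[
\lim_{r\to0}S_g(\chi_r\psi)=S_f(\psi)\ne0 .
\]
So $g$ is not zero, and $Z(g,\chi_r\psi)$ has a pole of order at least $l$ at $s_0$ for small
$r$. This proves Theorem~\ref{thm:poles} (ii). It also shows that $l\le n$, which completes
the proof of Theorem~\ref{thm:half} (i).

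\subsection{The asymptotic expansion}

Let ${\mathcal L}(\tau)$ be the left side of \eqref{eq:laplace}. The Mellin formula for
$e^{-x}-1$ gives
\[
{\mathcal L}(\tau)-{\mathcal L}(0)
=\frac1{2\pi i}\int_{\re s=1/2}\Gamma(-s)Z(f,\varphi)(s)\,\tau^s\,ds .
\]
The gamma function decays exponentially in vertical strips. By \eqref{eq:growth}, we may move
the contour to a line free of poles between $\re s=-\m(f)$ and $\re s=-\rho$. The residues
give \eqref{eq:laplace}. Conversely, for $0<\re s<1$,
\[
\Gamma(-s)Z(f,\varphi)(s)=\int_0^\infty\bigl({\mathcal L}(\tau)-{\mathcal L}(0)\bigr)\tau^{-s-1}\,d\tau .
\]
Inserting \eqref{eq:laplace} for $\tau\ge1$ continues the right side meromorphically to
$-\rho<\re s<1$. This proves Theorem~\ref{thm:half} (iii). \qed

\section{Some comments}

\subsection{Sharpness of the resolution theorem}

If $g$ admits a resolution, then near each of its zeros $|\nabla g|\ge c|g|^\vartheta$ for some
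$\vartheta<1$. Indeed, this holds for a unit times a monomial, and it descends because $\pi$ is
proper. The function \eqref{eq:example} violates this inequality along the $x$-axis, so the flat
correction cannot be omitted. Any function that agrees with \eqref{eq:example} to infinite order
along the $x$-axis violates it too. So the dense open subset in Theorem~\ref{thm:res} cannot be
replaced by all of $K$.

Corollary~\ref{cor:point} cannot be obtained by choosing $g$ in a quasianalytic class and
applying \cite{BiM04}. Suppose that $g$ has the divergent Taylor series
$\sum_k k!\,\re(x_1+ix_2)^k$. Its Laplacian is flat. In a quasianalytic algebra closed under
differentiation the Laplacian would vanish, and $g$ would be analytic, which is impossible.

\subsection{Exceptional test functions}\label{sec:test}

Let $n=1$ and $f(x)=e^{-1/x^2}$, so that $\m(f)=0$. If $\varphi=1$ near $0$, then $Z(f,\varphi)$
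differs by an entire function from $\int_1^\infty e^{-s\lambda}\lambda^{-3/2}d\lambda$. This
integral continues to the plane slit along $(-\infty,0]$. So the meagre set in
Theorem~\ref{thm:half} (ii) may contain natural test functions.

On the other hand, suppose that near $0$ we have $\varphi=x^{-3}e^{-1/x}\cos(x^{-2})$ for $x>0$
and $\varphi=0$ for $x\le0$. Up to an entire function,
\[
Z(f,\varphi)(s)=\tfrac14\bigl(G(s+i)+G(s-i)\bigr),\qquad
G(s)=\int_1^\infty e^{-s\lambda-\sqrt\lambda}\,d\lambda .
\]
The function $G$ continues to the slit plane by rotation of the path, and it is singular at $0$
by Landau's theorem. So $Z(f,\varphi)$ is singular at $s=\pm i$. The recent preprint
\cite[Theorem 1.2]{KMN26} asserts continuation to the slit plane for this $f$ and all test
functions of small support. The example shows that this assertion needs a further hypothesis on
the test function.

\subsection{Open problems}

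Theorem~\ref{thm:half} reduces the region of meromorphy to the single number $\m(f)$ and
characterizes it by \eqref{eq:laplace}. It does not compute that number from the geometry of $f$.
By Theorem~\ref{thm:poles} (i), the Taylor series at a non-flat point can never force $\m(f)$ to be
finite. We do not know whether the converse of the theorem of Bernstein, Gel'fand and Atiyah holds.

\begin{problem}
Suppose that $f$ is nowhere flat and $\m(f)=\infty$. Does $f$ admit a resolution of singularities
near each point of $U$?
\end{problem}

\end{document}
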